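\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\rp}{\mathbb{RP}}
\newcommand{\dd}{\mathcal{D}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Embedding and Disjointness of Minimal Lagrangian Surfaces]
{Obstructions to the Embedding and Disjointness of Minimal Lagrangian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A capacity for closed minimal Lagrangian surfaces in $\cp^2$ is defined from a two-point difference function, and is shown to be realized at an intersection point. Qualitatively, this shows that the Clifford torus is the only closed, orientable, embedded minimal Lagrangian surface in $\cp^2$, which is the Lagrangian counterpart of Lawson's conjecture. It also shows that any two closed immersed minimal Lagrangian surfaces meet. Quantitatively, every closed minimal Legendrian surface in $S^5$ other than a great sphere or a Harvey--Lawson torus has a Reeb chord shorter than $2\pi/3$.
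\end{abstract}

\maketitle

% ********************
\section{Introduction}
\label{sec:intro}

Immersed minimal surfaces often come in large families whose embedded members are rare. A similar contrast separates immersed Lagrangian submanifolds from embedded ones. This paper examines that contrast for surfaces in the complex projective plane that are both minimal and Lagrangian.

% **********
\subsection{Questions and Results}

Equip $\cc^3$ with the Hermitian product $\langle u,v\rangle=\sum u_j\bar v_j$, and let $\pi:S^5\to\cp^2$ be the Hopf map. Normalize the Fubini--Study metric so that $\pi$ is a Riemannian submersion; a complex line then has area $\pi$. The simplest minimal Lagrangian surfaces in $\cp^2$ are the totally geodesic $\rp^2$ and the \textbf{Clifford torus}
$$\{[z_1:z_2:z_3] \;:\; |z_1|=|z_2|=|z_3|\}.$$
We use the same names for their images under $U(3)$.

Topology gives one restriction on other examples. A closed oriented Lagrangian surface in $\cp^2$ is null-homologous, and its normal bundle is isomorphic to its tangent bundle. If it is connected and embedded, it is therefore a torus. Embedded Lagrangian tori are plentiful: Vianna \cite{vianna} found infinitely many Hamiltonian isotopy classes of monotone ones. So are immersed minimal Lagrangian tori \cite{castro-urbano,haskins}, which occur in families of every dimension \cite{carberry-mcintosh}.

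The Lagrangian counterpart of Lawson's conjecture asks whether a torus other than the Clifford torus can be Lagrangian, minimal, and embedded at once. Lawson's conjecture itself, on embedded minimal tori in $S^3$, was proved by Brendle \cite{brendle}. Our first theorem answers the question in $\cp^2$.

\begin{thm}\label{thm:clifford}
A closed, connected, orientable, embedded minimal Lagrangian surface in $\cp^2$ is a Clifford torus.
\end{thm}

\noindent
In particular, no exotic monotone torus is Hamiltonian isotopic to a minimal surface. The earlier characterizations of the Clifford torus that we know of assume a condition on the curvature \cite{yau,loy} or Hamiltonian stability \cite{urbano}. Under a symmetry assumption, Evans \cite{evans} showed that mean curvature flow with surgery carries monotone tori to the Clifford torus.

The method applies equally to two different surfaces, neither of which need be embedded.

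\begin{thm}\label{thm:frankel}
Any two closed immersed minimal Lagrangian surfaces in $\cp^2$, orientable or not, have a point in common.
\end{thm}

\noindent
Frankel's intersection theorems \cite{frankel1,frankel2} concern totally geodesic submanifolds, complex submanifolds, and minimal hypersurfaces, and do not cover this case. The statement becomes false if ``minimal'' is weakened to ``monotone'', since there is a monotone torus disjoint from $\rp^2$ \cite{wu}.

There is also a quantitative form of Theorem~\ref{thm:clifford}. Minimal Lagrangian surfaces lift to minimal Legendrian surfaces in $S^5$, which are the links of special Lagrangian cones in $\cc^3$. A \textbf{Reeb chord} of length $\ell>0$ of an immersion $X:\Sigma\to S^5$ is a pair of points with $X(y)=e^{i\ell}X(x)$. The lift of $\rp^2$ is the great sphere $S^5\cap\rr^3$, whose shortest chords have length $\pi$. The lift of the Clifford torus is the \textbf{Harvey--Lawson torus} \cite{harvey-lawson}
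$$T=\left\{\tfrac{1}{\sqrt3}(e^{i\theta_1},e^{i\theta_2},e^{i\theta_3}) \;:\; \theta_1+\theta_2+\theta_3=0\right\},$$
whose shortest chords have length $2\pi/3$. Again, we use the same names for unitary images.

\begin{thm}\label{thm:chord}
Let $X:\Sigma\to S^5$ be a minimal Legendrian immersion of a closed connected surface. If $X$ has no Reeb chord of length less than $2\pi/3$, then $X$ is a covering of a great sphere or of a Harvey--Lawson torus.
\end{thm}

\noindent
Embeddedness in $S^5$ would not be enough for this conclusion, as there are many other embedded minimal Legendrian tori \cite{haskins}.

% **********
\subsection{The Capacity Framework}

Our framework resembles the method that Sabloff and Traynor \cite{st} introduced for Lagrangian cobordisms. They study an embedded Lagrangian through a \emph{difference function} on pairs of points. Its critical values are symplectic areas of loops, each consisting of a path in the Lagrangian and a chord. On the wall where the chord has length zero, embeddedness leaves only the trivial critical value. Capacities selected from the critical values then give obstructions.

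We borrow their terms for analogous objects in $\cp^2$, with Legendrian lifts in place of generating families. The lifts are normalized to be \emph{special}; see Definition~\ref{defn:special}. For special Legendrian immersions $X:\Sigma\to S^5$ and $Y:\Sigma'\to S^5$, the difference function is
$$\Delta(x,y)=\langle Y(y),X(x)\rangle .$$
Its modulus records the length of the chord from $\pi X(x)$ to $\pi Y(y)$, and, when $X=Y$, its argument records the enclosed area. We measure the image of $\Delta$ against the closed region $\dd\subset\cc$ bounded by the deltoid
\begin{equation}\label{eqn:deltoid}
\gamma(t)=\tfrac13\left(2e^{it}+e^{-2it}\right).
\end{equation}
Setting $N(\zeta)=\min\{\mu\ge0:\zeta\in\mu\dd\}$, the capacity is $c(X,Y)=\max N\circ\Delta$.

\begin{thm}\label{thm:properties}
For special Legendrian immersions $X$ and $Y$ of closed surfaces, the capacity has the following properties.
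\begin{description}
\item[Invariance] $c(X,Y)=c(Y,X)=c(gX,gY)$ for all $g\in SU(3)$. Multiplying $X$ or $Y$ by a cube root of unity does not change $c(X,Y)$.
\item[Spectrality] There are points $x,y$ and a number $\ell\in\rr$ with
$$Y(y)=e^{i\ell}X(x)\qquad\text{and}\qquad c(X,Y)=N(e^{i\ell}).$$
\item[Non-Squeezing] $1\le c(X,Y)\le3$.
\item[Rigidity] If the domain of $X$ is connected, then $c(X,X)=1$ exactly when $X$ is a covering of a Harvey--Lawson torus.
\end{description}
\end{thm}

Spectrality is the main point. Where \cite{st} uses Morse theory, we use a second derivative test in which both points move. Two-point maximum principles of this kind are due to Huisken \cite{huisken}, Andrews \cite{andrews}, and Brendle \cite{brendle}, among others. The comparison of the length of a chord with the area that it cuts off appears, for plane curves, in work of Hamilton \cite{hamilton} and of Andrews and Bryan \cite{andrews-bryan}. The test succeeds here, in codimension two, because at a critical pair of points the special Legendrian condition determines the relative position of the two tangent planes.

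Section~\ref{sec:background} reviews Legendrian lifts. Section~\ref{sec:difference} studies the difference function and proves the two-point inequalities. The capacity is defined in Section~\ref{sec:capacity}, and Theorem~\ref{thm:properties} is proved in Section~\ref{sec:properties}. Section~\ref{sec:apps} deduces Theorems~\ref{thm:clifford}--\ref{thm:chord} and discusses non-orientable surfaces.

% ********************
\section{Background on Legendrian Lifts}
\label{sec:background}

The material in this section is standard; see \cite{harvey-lawson,haskins}. Closed surfaces are always assumed to be nonempty.

An immersion $X:\Sigma\to S^5$ of a surface is \textbf{Legendrian} if $\langle dX(v),X\rangle=0$ for every tangent vector $v$. Give $\Sigma$ the induced metric, identify $v$ with $dX(v)\in\cc^3$, and write $\nabla^2X$ for the Hessian of the $\cc^3$-valued function $X$. Differentiating the Legendrian condition gives
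$$\langle\nabla^2X(u,v),X\rangle=-\langle v,u\rangle .$$
The left side is symmetric in $u$ and $v$, so $\langle u,v\rangle$ is real. Hence $(X,e_1,e_2)$ is a unitary basis of $\cc^3$ whenever $e_1,e_2$ is an orthonormal basis of the tangent plane. Since $\nabla^2X$ is normal to $\Sigma$, we have
\begin{equation}\label{eqn:gauss}
\nabla^2X(u,v)=-\langle u,v\rangle X+i\sum_{k=1}^2C(u,v,e_k)\,e_k,
\end{equation}
where $C(u,v,w)=\im\langle\nabla^2X(u,v),w\rangle$. Differentiating $\im\langle v,w\rangle=0$ shows that the \textbf{cubic form} $C$ is totally symmetric. The immersion is minimal exactly when $C$ is trace-free, that is, when
\begin{equation}\label{eqn:laplace}
\nabla^2X(e_1,e_1)+\nabla^2X(e_2,e_2)=-2X .
\end{equation}

For a local orthonormal frame, let $U$ be the unitary matrix $(X,e_1,e_2)$ and write $\det U=e^{i\theta}$. Then
$$i\,d\theta(u)=\tr\left(U^{-1}dU(u)\right)=i\sum_kC(u,e_k,e_k).$$
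Thus $X$ is minimal if and only if $\theta$ is locally constant.

\begin{defn}\label{defn:special}
A Legendrian immersion is \textbf{special} if $\det(X,e_1,e_2)=\pm1$ for every orthonormal basis $e_1,e_2$ of every tangent plane.
\end{defn}

A special Legendrian immersion is minimal, and the sign of the determinant orients its domain. A minimal Legendrian immersion of a connected surface becomes special after multiplication by a unit complex number. Specialness is preserved by $SU(3)$, and in particular by the cube roots of unity.

\begin{exam}\label{exam:torus}
The torus $T$ is an orbit of the diagonal subgroup of $SU(3)$, so it is flat. Its tangent plane at $(1,1,1)/\sqrt3$ is $\{iv : v\in\rr^3,\ \sum v_j=0\}$. It follows that $T$ is special Legendrian. $\diamond$
\end{exam}

The curvature of the Hopf connection is a multiple of the K\"ahler form. Consequently, a Lagrangian immersion into $\cp^2$ has local Legendrian lifts, unique up to a constant phase. These lifts have the same metric and second fundamental form as the immersion \cite{reckziegel}, so they are minimal when it is.

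\begin{lem}\label{lem:lift}
Let $f:L\to\cp^2$ be a minimal Lagrangian immersion of a closed oriented surface. There are a three-sheeted covering $P:\Sigma\to L$ and a special Legendrian immersion $X:\Sigma\to S^5$ with $\pi\circ X=f\circ P$. The values of $X$ on a fiber of $P$ differ by cube roots of unity.
\end{lem}

\begin{proof}
For $q\in L$ and $z\in\pi^{-1}(f(q))$, lift a positive orthonormal basis of $T_qL$ to horizontal vectors $e_1,e_2$ at $z$. The unit complex number $\Theta(q,z)=\det(z,e_1,e_2)$ does not depend on the basis, and $\Theta(q,e^{it}z)=e^{3it}\Theta(q,z)$. So $\Sigma=\{\Theta=1\}$ is a three-sheeted covering of $L$. Put $X(q,z)=z$. By minimality, $\Theta$ is constant along a local Legendrian lift of $f$. Each local sheet of $X$ is therefore a constant multiple of such a lift, and is special Legendrian.
\end{proof}

The next statement is due to Yau \cite{yau} and to Ludden, Okumura, and Yano \cite{loy}. We recall its proof.

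\begin{prop}\label{prop:pinching}
Let $X$ be a special Legendrian immersion of a closed connected surface. If $|C(v,v,v)|\le1/\sqrt2$ for all unit vectors $v$, then $X$ is a covering of a great sphere or of a Harvey--Lawson torus.
\end{prop}

\begin{proof}
At a given point, choose an orthonormal basis whose first vector maximizes $C(v,v,v)$, and call the maximum $m$. Then $C_{111}=-C_{122}=m$ and $C_{112}=C_{222}=0$. By the Gauss equation, the curvature is $1-2m^2\ge0$. By the Codazzi equation, $C$ is the real part of a holomorphic cubic differential.

If the surface is a sphere, this differential vanishes, so $X$ is totally geodesic. Otherwise, the Gauss--Bonnet theorem shows that the surface is a flat torus and that $m\equiv1/\sqrt2$. A holomorphic differential on a flat torus is parallel. In suitable Euclidean coordinates on the universal cover, \eqref{eqn:gauss} is then a linear system for the frame $(X,e_1,e_2)$, with constant coefficients that do not depend on $X$. The frame of $T$ solves the same system, so the two frames differ by a constant unitary matrix.
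\end{proof}

% ********************
\section{Difference Functions for Special Legendrian Surfaces}
\label{sec:difference}

From here through Section~\ref{sec:properties}, $X:\Sigma\to S^5$ and $Y:\Sigma'\to S^5$ are special Legendrian immersions of closed surfaces.

% **********
\subsection{The Difference Function}

Define the \textbf{difference function} and the \textbf{wall} by
$$\Delta:\Sigma\times\Sigma'\to\cc,\quad\Delta(x,y)=\langle Y(y),X(x)\rangle,\qquad W=\{|\Delta|=1\}.$$
We have $|\Delta|\le1$. A pair $(x,y)$ lies on the wall exactly when $\pi X(x)=\pi Y(y)$, and in that case $Y(y)=\Delta(x,y)X(x)$.

\begin{rem}\label{rem:area}
The holonomy of the Hopf connection around the boundary of a disk of symplectic area $A$ is $e^{\pm2iA}$, with the sign depending on conventions. Suppose that $X=Y$ and $\Delta(x,y)\ne0$. Project a path from $x$ to $y$ into $\cp^2$ and close it up with the shortest geodesic. The resulting loop has holonomy $\Delta/|\Delta|$, so $\arg\Delta$ is twice the enclosed area, up to sign and modulo $2\pi$. This corresponds to the area formula for critical values in \cite{st}.
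\end{rem}

Embeddedness enters only through the next lemma.

\begin{lem}\label{lem:wall}
If $X=Y$ is the lift given by Lemma~\ref{lem:lift} of an embedding $f$, then $\Delta^3=1$ on $W$.
\end{lem}

\begin{proof}
If $(x,y)\in W$, then $f(P(x))=f(P(y))$. Hence $x$ and $y$ lie in the same fiber of $P$.
\end{proof}

Near the diagonal, the difference function detects the cubic form.

\begin{lem}\label{lem:taylor}
Let $X=Y$, and let $x(\tau)$ be a geodesic with unit initial velocity $v$. Then
$$\Delta(x(0),x(\tau))=1-\tfrac12\tau^2-\tfrac i6\,C(v,v,v)\,\tau^3+O(\tau^4).$$
\end{lem}

\begin{proof}
Put $g(\tau)=X(x(\tau))$. Then $\langle g',g\rangle=0$, and \eqref{eqn:gauss} gives $\langle g'',g\rangle=-1$. Differentiating the second identity gives $\langle g''',g\rangle=-\langle g'',g'\rangle=-iC(g',g',g')$.
\end{proof}

\begin{exam}\label{exam:trace}
For the torus $T$, the values of $\Delta$ are the numbers $\frac13\tr g$ with $g\in SU(3)$ diagonal. The matrices $g=\operatorname{diag}(e^{it},e^{it},e^{-2it})$ give the curve \eqref{eqn:deltoid}, which is classically known to bound the set of these values. This explains the choice of $\dd$. $\diamond$
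\end{exam}

% **********
\subsection{First and Second Variation off the Wall}

Fix a unit complex number $\nu$ and put $Z=\bar\nu Y$, so that $\bar\nu\Delta=\langle Z,X\rangle$. The immersion $Z$ is minimal and Legendrian, and its frames have determinant $\pm\bar\nu^3$.

\begin{lem}\label{lem:frames}
Let $(x,y)\notin W$ be a critical point of $\re(\bar\nu\Delta)$. Put $\zeta=\bar\nu\Delta(x,y)$ and $s=\sqrt{1-|\zeta|^2}$. There are orthonormal bases $e_1,e_2$ of the tangent plane of $X$ at $x$ and $f_1,f_2$ of the tangent plane of $Z$ at $y$ such that
$$Z=\zeta X+is\,e_1,\qquad f_1=is\,X+\bar\zeta\,e_1,\qquad f_2=w\,e_2,$$
where $w$ is a unit complex number with $\re w=|\re\nu^3|$.
\end{lem}

\begin{proof}
Criticality in the first variable says that $\langle Z,e\rangle$ is imaginary for every tangent vector $e$ of $X$. Expanding $Z$ in a unitary frame of $X$ gives $Z=\zeta X+is\,e_1$ for some unit tangent vector $e_1$ of $X$. In the same way, criticality in the second variable gives $X=\bar\zeta Z-is\,f_1$ for some unit tangent vector $f_1$ of $Z$. Substituting the first equation into the second, and using $s>0$, yields the formula for $f_1$.

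Complete $e_1$ and $f_1$ to orthonormal bases of the two tangent planes. The pairs $(X,e_1)$ and $(Z,f_1)$ span the same complex plane, and both $e_2$ and $f_2$ are orthogonal to it. Hence $f_2=we_2$ with $|w|=1$. Taking determinants,
$$\pm\bar\nu^3=\det(Z,f_1,f_2)=(|\zeta|^2+s^2)\,w\,\det(X,e_1,e_2)=\pm w .$$
So $|\re w|=|\re\nu^3|$. Finally, replace $f_2$ by $-f_2$ if necessary.
\end{proof}

We can now restrict the shape of the boundary of the image of $\Delta$.

\begin{prop}\label{prop:two-point}
Let $(x,y)\notin W$, and define real functions $a$ and $b$ on $\Sigma\times\Sigma'$ by
$$a+ib=\bar\nu\,\bigl(\Delta-\Delta(x,y)\bigr).$$
Suppose that $a\le\phi(b)$ near $(x,y)$, where $\phi$ is smooth, $\phi(0)=\phi'(0)=0$, and $\phi''(0)=k$. Then, with $p=\re(\bar\nu\Delta(x,y))$,
\begin{align}
|\re\nu^3|&\le3p,\label{eqn:first}\\
|\re\nu^3|-p&\le2k\left(1-|\Delta(x,y)|^2\right).\label{eqn:second}
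\end{align}
\end{prop}

\begin{proof}
The function $a-\phi(b)$ has a local maximum at $(x,y)$. Hence $da=0$ there, so Lemma~\ref{lem:frames} applies. Moreover, along any curve that passes through $(x,y)$ at time $0$,
\begin{equation}\label{eqn:test}
a''(0)\le k\,b'(0)^2 .
\end{equation}

Fix $\epsilon=\pm1$. Let $\zeta_1(\tau)$ and $\zeta_2(\tau)$ be the values of $\langle Z,X\rangle$ along the geodesics of $\Sigma\times\Sigma'$ with initial velocities $(e_1,\epsilon f_1)$ and $(e_2,f_2)$, respectively. By Lemma~\ref{lem:frames},
\begin{align*}
\zeta_1'(0)&=\langle Z,e_1\rangle+\epsilon\langle f_1,X\rangle=is(1+\epsilon),\\
\zeta_2'(0)&=\langle Z,e_2\rangle+\langle f_2,X\rangle=0 .
\end{align*}
In the sum of the second derivatives, the Hessians of $X$ and $Z$ appear only through their traces. By \eqref{eqn:laplace},
\begin{align*}
\zeta_1''(0)+\zeta_2''(0)
&=\langle-2Z,X\rangle+\langle Z,-2X\rangle+2\epsilon\langle f_1,e_1\rangle+2\langle f_2,e_2\rangle\\
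&=-4\zeta+2\epsilon\bar\zeta+2w .
\end{align*}
Adding the inequalities \eqref{eqn:test} for the two geodesics gives
$$-4p+2\epsilon p+2|\re\nu^3|\le k\,s^2(1+\epsilon)^2 .$$
The choice $\epsilon=-1$ gives \eqref{eqn:first}, and the choice $\epsilon=1$ gives \eqref{eqn:second}.
\end{proof}

% ********************
\section{A Capacity for Special Legendrian Surfaces}
\label{sec:capacity}

% **********
\subsection{Definition of the Capacity}

Write $S(t)=\sin(3t/2)$. Direct computation from \eqref{eqn:deltoid} gives
\begin{equation}\label{eqn:gamma}
|\gamma|^2=1-\tfrac89S^2,\qquad \gamma'=-\tfrac43S\,e^{-it/2},\qquad \im(\bar\gamma\gamma')=\tfrac49S^2 .
\end{equation}
The curve $\gamma(t)=\frac23e^{it}(1+\frac12e^{-3it})$ winds once around the origin, and by the last identity its argument is strictly increasing. So $\gamma$ bounds a compact star-shaped region $\dd$, and the function $N$ of the introduction is the continuous function determined by $N(\mu\gamma(t))=\mu$ for $\mu\ge0$. By \eqref{eqn:gamma},
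\begin{equation}\label{eqn:gauge}
|\zeta|\le N(\zeta)\le3|\zeta| .
\end{equation}

Since $\gamma(-t)=\overline{\gamma(t)}$ and $\gamma(t+2\pi/3)=e^{2\pi i/3}\gamma(t)$, the function $N$ is invariant under conjugation and under multiplication by cube roots of unity. The cube roots of unity are the cusps of $\dd$, and $N(\zeta)=|\zeta|$ on the three rays through them. The arc $0<t<2\pi/3$ of $\gamma$ is the part of the deltoid in the open sector
$$V=\{\zeta\ne0 \;:\; 0<\arg\zeta<2\pi/3\}.$$

\begin{defn}
The \textbf{capacity} of the pair $(X,Y)$ is
$$c(X,Y)=\max_{\Sigma\times\Sigma'}N\circ\Delta .$$
Equivalently, it is the least $\mu$ such that $\mu\dd$ contains the image of $\Delta$.
\end{defn}

% **********
\subsection{Foundational Properties}

We need to understand contact between the image of $\Delta$ and a deltoid, first at a cusp and then at a smooth point.

At the cusp $1$, we have $\gamma(t)=1-t^2+\frac i3t^3+O(t^4)$. Near this point, $\dd$ is the region between the branches $t\ge0$ and $t\le0$. Hence
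\begin{equation}\label{eqn:cusp}
|\im\zeta|\le\left(\tfrac13+o(1)\right)(1-\re\zeta)^{3/2}\qquad\text{as $\zeta\to1$ in $\dd$.}
\end{equation}
In particular, no round disk of positive radius inside $\dd$ contains a cusp.

\begin{lem}\label{lem:cusp}
Let $X=Y$, with $\Sigma$ connected. If $\Delta$ maps a neighborhood of the diagonal into $\dd$, then $X$ is a covering of a great sphere or of a Harvey--Lawson torus.
\end{lem}

\begin{proof}
Insert the expansion of Lemma~\ref{lem:taylor} into \eqref{eqn:cusp}, divide by $|\tau|^3$, and let $\tau\to0$. This gives $\frac16|C(v,v,v)|\le\frac13\,2^{-3/2}$, that is, $|C(v,v,v)|\le1/\sqrt2$. Now apply Proposition~\ref{prop:pinching}.
\end{proof}

For $0<t<2\pi/3$, put $\nu(t)=ie^{-it/2}$. Then $S=S(t)>0$, and
\begin{equation}\label{eqn:normal}
\bar\nu\gamma=\tfrac13S-i\cos(3t/2),\qquad|\re\nu^3|=S .
\end{equation}
By \eqref{eqn:gamma} and \eqref{eqn:normal}, $\nu(t)$ is the outward unit normal of $\mu\dd$ at $\mu\gamma(t)$, for any $\mu>0$.

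\begin{prop}\label{prop:contact}
Let $0<t<2\pi/3$, $0<\mu<3$, and $\delta\ge0$, and put $\nu=\nu(t)$. Suppose that $N(\Delta+\delta\nu)$ has a local maximum at a point $(x,y)\notin W$, and that
$$\Delta(x,y)+\delta\nu=\mu\gamma(t).$$
Then $\mu=1$ and $\delta=0$.
\end{prop}

\begin{proof}
Use the coordinates $a+ib=\bar\nu(\zeta-\mu\gamma(t))$ on $\cc$. By \eqref{eqn:gamma}, the velocity of the curve $r\mapsto\mu\gamma(t+r)$ in these coordinates is
$$\tfrac43\mu\,S(t+r)\left(\sin\tfrac r2+i\cos\tfrac r2\right).$$
So, near $\mu\gamma(t)$, the region $\mu\dd$ has the form $\{a\le\phi(b)\}$, where
$$\phi(0)=\phi'(0)=0,\qquad \phi''(0)=\frac{3}{8\mu S},\qquad S=S(t).$$
By hypothesis, $\Delta+\delta\nu$ takes values in $\mu\dd$ near $(x,y)$. Proposition~\ref{prop:two-point} therefore applies with $k=3/(8\mu S)$. By \eqref{eqn:normal},
$$p=\tfrac13\mu S-\delta,\qquad|\Delta(x,y)|^2=p^2+\mu^2(1-S^2).$$

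Inequality \eqref{eqn:first} reads $S\le\mu S-3\delta$, so $\mu\ge1$. Inequality \eqref{eqn:second} reads
$$\tfrac43\mu S\,(S-p)\le1-p^2-\mu^2(1-S^2).$$
Substituting the value of $p$ and collecting terms, we obtain
$$(\mu-1)\left(1+\mu-\tfrac43\mu S^2\right)+\tfrac23\mu S\,\delta+\delta^2\le0 .$$
Since $1+\mu-\frac43\mu S^2\ge1-\frac13\mu>0$, all three summands are nonnegative. Hence they all vanish.
\end{proof}

% ********************
\section{Properties of the Capacity}
\label{sec:properties}

We now prove the four parts of Theorem~\ref{thm:properties}.

\subsection{Invariance}

Exchanging $X$ and $Y$ conjugates the values of $\Delta$. Applying $g\in SU(3)$ to both immersions leaves $\Delta$ unchanged. Multiplying one of them by a cube root of unity multiplies $\Delta$ by a cube root of unity. None of these operations changes the values of $N\circ\Delta$.

\subsection{Spectrality}

We must show that $N\circ\Delta$ attains its maximum $c=c(X,Y)$ at some point of the wall. To handle the borderline value $\mu=1$ in Proposition~\ref{prop:contact}, we thicken the image of $\Delta$ slightly.

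\begin{proof}[Proof of Spectrality]
If $c=3$, then \eqref{eqn:gauge} shows that every maximum point lies on $W$. Suppose that $c<3$. For $\delta>0$, put
$$\mu_\delta=\max\left\{N\bigl(\Delta(x,y)+\delta u\bigr) \;:\; (x,y)\in\Sigma\times\Sigma',\ |u|\le1\right\},$$
and let $(x_\delta,y_\delta,u_\delta)$ realize this maximum. Then $\mu_\delta>0$, and $\mu_\delta\to c$ as $\delta\to0$. We claim that $(x_\delta,y_\delta)\in W$ whenever $\mu_\delta<3$.

The closed disk of radius $\delta$ about $\Delta(x_\delta,y_\delta)$ lies in $\mu_\delta\dd$, and it meets the boundary of that region at $\Delta(x_\delta,y_\delta)+\delta u_\delta$. By \eqref{eqn:cusp}, this point is not a cusp. After multiplying $Y$ and $u_\delta$ by a cube root of unity, which does not change $W$, we may write it as $\mu_\delta\gamma(t)$ with $0<t<2\pi/3$. The disk is tangent to the deltoid there, so $u_\delta=\nu(t)$. Thus $(x_\delta,y_\delta)$ maximizes $N(\Delta+\delta\nu(t))$. Since $\delta>0$, Proposition~\ref{prop:contact} shows that $(x_\delta,y_\delta)\in W$, as claimed.

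The wall is compact. Along a sequence $\delta\to0$, the points $(x_\delta,y_\delta)$ therefore converge to a point $(x,y)\in W$, and $N(\Delta(x,y))=c$. Writing $\Delta(x,y)=e^{i\ell}$, we have $Y(y)=e^{i\ell}X(x)$.
\end{proof}

\subsection{Non-Squeezing}

By Spectrality, $c(X,Y)$ is the value of $N$ at a unit complex number. By \eqref{eqn:gauge}, it lies in $[1,3]$.

\subsection{Rigidity}

Suppose that $c(X,X)=1$. Then $\Delta$ takes all of its values in $\dd$, so by Lemma~\ref{lem:cusp}, $X$ covers a great sphere or a Harvey--Lawson torus. For a great sphere, $\Delta$ takes the value $-1$, and $N(-1)=3$ because $\gamma(\pi)=-\frac13$. This leaves only the torus.

Conversely, if $z$ and $e^{i\ell}z$ both lie on a Harvey--Lawson torus, then $e^{3i\ell}=1$. For a covering $X$ of such a torus, Spectrality gives $c(X,X)=1$.

% ********************
\section{Applications and Extensions}
\label{sec:apps}

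% **********
\subsection{Obstructions to Embedding and Disjointness}

\begin{proof}[Proof of Theorem~\ref{thm:clifford}]
Orient the surface $L$, and let $X$ be the restriction of its lift from Lemma~\ref{lem:lift} to a connected component. By Spectrality and Lemma~\ref{lem:wall}, $c(X,X)$ is the value of $N$ at a cube root of unity. Hence $c(X,X)=1$. By Rigidity, the image of $X$ is a Harvey--Lawson torus. Its projection $L$ is therefore a Clifford torus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frankel}]
Passing to orientation covers does not change the images, so we may assume that both surfaces are oriented. Let $X$ and $Y$ be their lifts from Lemma~\ref{lem:lift}. Spectrality provides points with $Y(y)=e^{i\ell}X(x)$, and then $\pi X(x)=\pi Y(y)$ lies on both surfaces.
\end{proof}

The argument also says something about the double points that must occur. Two oriented Lagrangian planes in a tangent space of $\cp^2$ differ by a unitary map, whose determinant depends only on the planes. Call it their \textbf{relative phase}.

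\begin{cor}
Let $f$ be a minimal Lagrangian immersion of a closed, connected, oriented surface into $\cp^2$. Unless $f$ is a covering of a Clifford torus, it has a double point at which the two tangent planes have relative phase different from $1$.
\end{cor}

\begin{proof}
Let $X$ be a connected component of the lift of $f$. By Non-Squeezing and Rigidity, $c(X,X)>1$. By Spectrality, there are points with $X(y)=e^{i\ell}X(x)$ and $e^{3i\ell}\ne1$. They lie in different fibers of $P$, and so give a double point of $f$.

Let $e_1,e_2$ and $e_1',e_2'$ be positive orthonormal bases at $x$ and $y$. By the construction of the lift, $\det(X(x),e_1,e_2)=\det(X(y),e_1',e_2')=1$. The second tangent plane of $f$ lifts at $X(x)$ to the span of $e^{-i\ell}e_1'$ and $e^{-i\ell}e_2'$. The relative phase is therefore $\det(X(x),e^{-i\ell}e_1',e^{-i\ell}e_2')=e^{-3i\ell}$.
\end{proof}

% **********
\subsection{Short Reeb Chords}

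Proposition~\ref{prop:contact} is local, so it can be applied to one arc of the deltoid at a time.

\begin{proof}[Proof of Theorem~\ref{thm:chord}]
Multiplying $X$ by a unit complex number does not change its chords, so we may assume that $X$ is special. Take $Y=X$. The hypothesis says that $\Delta^{-1}(V)$ does not meet the wall.

Let $\mu$ be the maximum of $N\circ\Delta$ on the compact set $\Delta^{-1}(\overline V)$, attained at $(x,y)$, and suppose that $\mu>1$. On the two rays that bound $V$, we have $N(\zeta)=|\zeta|$. Since $|\Delta|\le1$, it follows that $\Delta(x,y)$ lies in the open sector $V$. Thus $(x,y)$ is a local maximum of $N\circ\Delta$ on $\Sigma\times\Sigma$, and it is not on the wall. By \eqref{eqn:gauge}, $\mu<3$. Proposition~\ref{prop:contact}, with $\delta=0$, now gives $\mu=1$, a contradiction.

Hence every value of $\Delta$ in $\overline V$ lies in $\dd$. Since $\Delta(y,x)=\overline{\Delta(x,y)}$, the same holds in the conjugate sector. The two closed sectors cover a neighborhood of $1$, so Lemma~\ref{lem:cusp} completes the proof.
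\end{proof}

% **********
\subsection{Non-Orientable Surfaces and Higher Dimensions}

Theorem~\ref{thm:chord} allows orientability to be replaced by a condition on areas.

\begin{cor}\label{cor:nonorientable}
Let $L\subset\cp^2$ be a closed, connected, embedded minimal Lagrangian surface. If no disk with boundary on $L$ has symplectic area $\pi/6$, then $L$ is a Clifford torus or a totally geodesic $\rp^2$.
\end{cor}

\begin{proof}
The square of $\det(X,e_1,e_2)$ is constant along a Legendrian lift of $L$, and multiplying $X$ by $e^{i\ell}$ multiplies it by $e^{6i\ell}$. So the holonomy group of the Hopf connection over $L$ is cyclic of order $d$ dividing $6$.

Suppose that $d=6$. By Remark~\ref{rem:area}, some loop in $L$ bounds a disk whose area is $\pm\pi/6$ modulo $\pi$. Reversing the disk if necessary and attaching a sphere of suitable degree gives a disk of area $\pi/6$, contrary to the hypothesis.

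Thus $d\le3$. A connected $d$-sheeted covering of $L$ has a minimal Legendrian lift. Since $L$ is embedded, the lengths of its chords are multiples of $2\pi/d$, so Theorem~\ref{thm:chord} applies.
\end{proof}

\begin{rem}
We do not settle the case $d=6$, which can occur only for non-orientable surfaces. In that case $\Delta$ takes the value $e^{i\pi/3}\in V$ on the wall, and the capacity gives no information. The method is also specific to surfaces. In $\cp^n$, the analogue of Lemma~\ref{lem:frames} produces $n-1$ phases in place of $w$, and the determinant controls only their product.
\end{rem}

\begin{thebibliography}{99}

\bibitem{andrews}
B.~Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. \textbf{16} (2012), 1413--1418.

\bibitem{andrews-bryan}
B.~Andrews and P.~Bryan, \emph{A comparison theorem for the isoperimetric profile under curve-shortening flow}, Comm. Anal. Geom. \textbf{19} (2011), 503--539.

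\bibitem{brendle}
S.~Brendle, \emph{Embedded minimal tori in $S^3$ and the Lawson conjecture}, Acta Math. \textbf{211} (2013), 177--190.

\bibitem{carberry-mcintosh}
E.~Carberry and I.~McIntosh, \emph{Minimal Lagrangian $2$-tori in $\cp^2$ come in real families of every dimension}, J. London Math. Soc. (2) \textbf{69} (2004), 531--544.

\bibitem{castro-urbano}
I.~Castro and F.~Urbano, \emph{New examples of minimal Lagrangian tori in the complex projective plane}, Manuscripta Math. \textbf{85} (1994), 265--281.

\bibitem{evans}
C.~G.~Evans, \emph{Lagrangian mean curvature flow in the complex projective plane}, preprint, 2022.

\bibitem{frankel1}
T.~Frankel, \emph{Manifolds with positive curvature}, Pacific J. Math. \textbf{11} (1961), 165--174.

\bibitem{frankel2}
T.~Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. (2) \textbf{83} (1966), 68--73.

\bibitem{hamilton}
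R.~S.~Hamilton, \emph{Isoperimetric estimates for the curve shrinking flow in the plane}, Modern methods in complex analysis, Ann. of Math. Stud., vol.~137, Princeton Univ. Press, 1995, 201--222.

\bibitem{harvey-lawson}
R.~Harvey and H.~B.~Lawson, Jr., \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982), 47--157.

\bibitem{haskins}
M.~Haskins, \emph{Special Lagrangian cones}, Amer. J. Math. \textbf{126} (2004), 845--871.

\bibitem{huisken}
G.~Huisken, \emph{A distance comparison principle for evolving curves}, Asian J. Math. \textbf{2} (1998), 127--133.

\bibitem{loy}
G.~D.~Ludden, M.~Okumura, and K.~Yano, \emph{A totally real surface in $\cp^2$ that is not totally geodesic}, Proc. Amer. Math. Soc. \textbf{53} (1975), 186--190.

\bibitem{reckziegel}
H.~Reckziegel, \emph{Horizontal lifts of isometric immersions into the bundle space of a pseudo-Riemannian submersion}, Global differential geometry and global analysis 1984, Lecture Notes in Math., vol.~1156, Springer, 1985, 264--279.

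\bibitem{st}
J.~M.~Sabloff and L.~Traynor, \emph{Obstructions to the existence and squeezing of Lagrangian cobordisms}, J. Topol. Anal. \textbf{2} (2010), 203--232; arXiv:0808.1274.

\bibitem{urbano}
F.~Urbano, \emph{Index of Lagrangian submanifolds of $\cp^n$ and the Laplacian of $1$-forms}, Geom. Dedicata \textbf{48} (1993), 309--318.

\bibitem{vianna}
R.~Vianna, \emph{Infinitely many exotic monotone Lagrangian tori in $\cp^2$}, J. Topol. \textbf{9} (2016), 535--551.

\bibitem{wu}
W.~Wu, \emph{On an exotic Lagrangian torus in $\cp^2$}, Compos. Math. \textbf{151} (2015), 1372--1394.

\bibitem{yau}
S.-T.~Yau, \emph{Submanifolds with constant mean curvature. I}, Amer. J. Math. \textbf{96} (1974), 346--366.

\end{thebibliography}

\end{document}
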